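\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\Leb}{\mathcal L}
\newcommand{\Hau}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\res}{\mathbin{\llcorner}}

\begin{document}

\title[The rank-one theorem to all orders]{The rank-one theorem to all orders:\\ Taylor expansions of Lebesgue null sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Lebesgue null set in $\R^n$ carries a field of formal hypersurfaces which osculates every $C^k$ hypersurface to order $k$, at almost every point where the hypersurface meets the set. The normal to this field is characteristic for all PDE-constrained measures at once. Alberti's rank-one theorem is a special case of the first-order statement.
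\end{abstract}

\maketitle

The rank-one theorem of G. Alberti \cite{A} says, in geometric terms, that the level sets of two $BV$ functions are tangent almost everywhere on the common singular part of their derivatives. Our purpose is to prove that this tangency is the first term of a Taylor expansion, and that the whole expansion can be read off from a null set carrying the singular part.

\begin{theorem}
Let $n\ge2$ and let $E\subset\R^n$ be a Borel set with $\Leb^n(E)=0$. There is a Borel field $(\mathcal S_x)_{x\in E}$ of formal hypersurfaces, with unit normals $\nu(x)$, having the following properties.
\begin{enumerate}
\item[(i)] For every $k\ge1$, every hypersurface $\Sigma\subset\R^n$ of class $C^k$ has contact of order $k$ with $\mathcal S_x$ at $\Hau^{n-1}$-a.e. $x\in\Sigma\cap E$.
\item[(ii)] Let $\mathcal A=\sum_{|\alpha|\le k}A_\alpha\partial^\alpha$, $k\geq 1$, be any linear operator with smooth matrix coefficients on an open set $\Omega\subset\R^n$, and let $\mu$ be any vector-valued Radon measure on $\Omega$ such that $\mathcal A\mu$ is a measure. Then
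\[
\sum_{|\alpha|=k}\nu(x)^\alpha A_\alpha(x)\frac{d\mu}{d|\mu|}(x)=0\qquad\text{for $|\mu|$-a.e. }x\in E\cap\Omega .
\]
\end{enumerate}
\end{theorem}

A {\em formal $d$-dimensional submanifold} at $x$ is the graph through $x$ of a formal power series over a coordinate $d$-plane; it is a {\em formal hypersurface} if $d=n-1$. A field of such objects is Borel if the plane and the coefficients are Borel functions of $x$. A submanifold has {\em contact of order $k$} with a formal one if, near $x$, it is the graph over the same plane of a map with the same Taylor polynomial of degree $k$. The essential point in the Theorem is that $\mathcal S_x$ depends on $E$ alone. In particular, an arbitrary null set has a second fundamental form. By Fubini's theorem, no set of positive measure satisfies (i), even for $k=1$. Nor can formal hypersurfaces be replaced by germs: consider two smooth graphs which coincide exactly over a nowhere dense set of positive measure.

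Let $u\in BV(\Omega,\R^m)$ and let $E$ be a null set carrying the singular part $D_su$. Applying (ii) to the curl we obtain $D_su=a\otimes\nu\,|D_su|$ for some map $a$, which is Alberti's theorem. By the coarea formula (see \cite{AFP}), $|D_su_i|$ is the integral in $t$ of the measures $\Hau^{n-1}\res(E\cap\partial^*\{u_i>t\})$. Thus (i) adds that, whenever these level sets are $C^k$-rectifiable, their curvatures and all their higher invariants up to order $k$ are given a.e. on $E$ by functions of the point which do not depend on $i$, $t$ or $u$.

The earlier results in this direction are of first order. After \cite{A}, a short geometric proof of the rank-one theorem was found by A. Massaccesi and D. Vittone \cite{MV}; their reduction to a statement on transversal hypersurfaces is our starting point. G. De Philippis and F. Rindler \cite{DR} proved (ii) with a direction $\nu(x)$ that may depend on $\mathcal A$ and $\mu$. Their theorem was carried over to Carnot groups in \cite{DMMPR,DGMV}, and refined in \cite{BW,GR}. For sets, the case $n=2$, $k=1$ of (i) is due to G. Alberti, M. Cs\"ornyei and D. Preiss \cite{ACP}, who asked whether null sets in $\R^n$ have a field of hyperplanes tangent to all curves. A positive answer was announced by M. Cs\"ornyei and P. Jones; see \cite{DES} for a discussion and \cite{G} for the recent solution of a closely related problem. That answer is the case $\mathcal A=\operatorname{div}$ of (ii), and we claim no priority for it. To our knowledge (ii) is new for general operators, and (i) is new for every $k\ge2$, even in the plane and even for two decompositions of a single singular measure.

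We record two consequences. The first one concerns higher codimension.

\begin{corollary}\label{c1}
Let $1\le d<n$ and let $E\subset\R^n$ be a Borel set with $\Hau^{d+1}(E)=0$. There is a Borel field $(\mathcal S_x)_{x\in E}$ of formal $d$-dimensional submanifolds such that, for every $k\ge1$, every $d$-dimensional $C^k$ submanifold $\Sigma$ has contact of order $k$ with $\mathcal S_x$ at $\Hau^d$-a.e. $x\in\Sigma\cap E$.
\end{corollary}

The second one uses all orders at once. By (i), the germ of a real analytic hypersurface can be recovered from almost any {\em single} point that it has in $E$. In terms of measures this reads as follows. Let $T\subset\R^d$ be open and connected, and let $\mathcal O\subset C(T)$ be the Borel set of real analytic functions.

\begin{corollary}\label{c2}
Let $\mathbb P$ be a Borel probability measure on $\mathcal O$ and let $\mathrm{ev}_t(f):=f(t)$. For a.e. $t\in T$ there is a Borel set $G_t\subset\mathcal O$ such that
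\[
\mathrm{ev}_t\text{ is injective on }G_t\qquad\text{and}\qquad(\mathrm{ev}_t)_\#\big(\mathbb P\res(\mathcal O\setminus G_t)\big)\ll\Leb^1 .
\]
Moreover, two probability measures on $\mathcal O$ coincide as soon as their images under $\mathrm{ev}_t$ are equal and singular for all $t$ in a set of positive measure.
\end{corollary}

No transversality is assumed; for related injectivity statements about transversal families see \cite{T}. To illustrate the strength of Corollary \ref{c2}, we shall deduce from it in a few lines the theorem of B. Solomyak \cite{S} on Bernoulli convolutions.

The proof of (i) lifts graphs to a space of jets, where contact of order exactly $k$ becomes a crossing of horizontal curves. This device is familiar in incidence geometry, see \cite{ESZ}. For one fixed measure in the plane, one could then appeal to \cite{DMMPR}. For a set there is no reference measure to blow up, and we use instead the Lemma below, which also gives (ii).

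To state it, we consider a Carnot group $\G$, left-invariant horizontal vector fields $X_1,\dots,X_q$ and an operator $L$ of order $r$, of one of two kinds.
\begin{enumerate}
\item[(A)] $\G=\R^n$, $X_i=\partial_i$ and $L=P(\partial)$, where $P$ is a real homogeneous polynomial of even degree $r\geq 2$, positive outside the origin.
\item[(B)] $\G$ is the jet group $J^k=\R^{k+2}$ (see \cite{W}), with coordinates $(t,y_0,\dots,y_k)$ and
\[
X_1=\partial_t+\sum_{i<k}y_{i+1}\partial_{y_i},\qquad X_2=\partial_{y_k},\qquad L=X_1^2+X_2^2,\qquad r=2 .
\]
For $k=0$ this is a particular case of (A).
\end{enumerate}
In both cases the Lebesgue measure, also denoted by $|\cdot|$, is a bi-invariant Haar measure. We write $\nabla^j\varphi:=(X_{i_1}\cdots X_{i_j}\varphi)_{i_1,\dots,i_j}$ and $V:=\R^{q^r}$, and we let $\lambda\in V$ be the symmetric tensor of coefficients of $L$, so that $L\varphi=\langle\lambda,\nabla^r\varphi\rangle$. A finite $V$-valued measure $\mu$ on $\G$ is {\em admissible} if, for some constant $C_\mu$,
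\begin{equation}\label{adm}
\Big|\int\langle\nabla^r\varphi,d\mu\rangle\Big|\le C_\mu\max_{0\le j<r}\|\nabla^j\varphi\|_\infty\qquad\text{for all }\varphi\in C^\infty_c(\G).
\end{equation}
We allow a parameter $s\in\R^\ell$, $\ell\geq 0$, on which the fields $X_i$ do not act; $\R^0$ is a point of mass one.

\begin{lemma}
Let $E\subset\R^\ell\times\G$ be a Lebesgue null Borel set. There is a bounded Borel map $M:E\to V$ with $\langle\lambda,M\rangle\ge1$ such that, for all $s$ outside a null subset of $\R^\ell$ and all admissible measures $\mu$,
\[
\Big\langle M(s,z),\frac{d\mu}{d|\mu|}(z)\Big\rangle=0\qquad\text{for $|\mu|$-a.e. $z$ with }(s,z)\in E .
\]
\end{lemma}

We first derive our results from the Lemma, which is proved at the end of the paper.

\begin{proof}[Proof of the Theorem]
{\em Step 1: the normal field.} We identify the space $\mathcal P_r$ of real homogeneous polynomials of degree $r$ on $\R^n$ with the symmetric tensors, so that $P(\partial)\varphi=\langle P,\nabla^r\varphi\rangle$. For every $P$ as in (A), the Lemma with $\ell=0$ provides a field $M_P$ on $E$. As $M_P$ is bounded, $\langle M_P,P'\rangle>0$ on all of $E$ for every $P'$ in a neighbourhood of $P$. By the Lindel\"of property we can therefore select countably many of these fields, say $M_h$ of order $r_h$, in such a way that
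\begin{equation}\label{sep}
\text{for every $P\in\mathcal P_r$ as in (A) there is $h$ with $r_h=r$ and $\langle M_h,P\rangle>0$ on $E$.}
\end{equation}
For $x\in E$ and $k\ge1$ set
\begin{align*}
W_k(x)&:=\{p\in\mathcal P_k:\ \langle M_h(x),\xi^\beta p\rangle=0\text{ for all $h,\beta$ with }|\beta|+k=r_h\},\\
Z(x)&:=\{\xi\in\mathbb S^{n-1}:\ p(\xi)=0\text{ for all $k\geq 1$ and }p\in W_k(x)\}.
\end{align*}
The compact set $Z(x)$ is not empty. Otherwise, finitely many $p_i\in W_{k_i}(x)$ would have no common zero on the sphere. With $r:=2\max k_i$, the polynomial $\sum_i|\xi|^{r-2k_i}p_i^2$ would then be positive outside the origin and annihilated by every $M_h(x)$ of order $r$, against \eqref{sep}. The orthogonal projection onto $W_k(x)$ is Borel in $x$, so $\{(x,\xi):\xi\in Z(x)\}$ is a Borel set. A Borel set with nonempty compact sections has a Borel selection \cite[Theorem 18.18]{K}; let $\nu(x)\in Z(x)$ be one.

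Let $\mathcal A,\mu$ be as in (ii). By the Leibniz rule, the $i$-th row of the system gives an equation $\sum_{|\alpha|\le k}\partial^\alpha\mu_\alpha=0$ for scalar Radon measures $\mu_\alpha$, where $\mu_\alpha=(A_\alpha\mu)_i$ if $|\alpha|=k$. Put $p_x(\xi):=\sum_{|\alpha|=k}\frac{d\mu_\alpha}{d|\mu|}(x)\xi^\alpha$. Given $\psi\in C_c^\infty(\Omega)$ and $|\beta|+k=r_h$, we test the equation with $\psi\,\partial^\beta\varphi$ and find that the $\mathcal P_{r_h}$-valued measure $\psi(x)\,\xi^\beta p_x\,d|\mu|(x)$ is admissible. Since countably many $h,\beta,\psi$ suffice, $p_x\in W_k(x)$ for $|\mu|$-a.e. $x\in E\cap\Omega$. At these points $p_x(\nu(x))=0$, which proves (ii).

The tangent vector measure of a compact embedded $C^1$ arc has divergence equal to a difference of Dirac masses. Every $C^1$ curve $\gamma$ is locally such an arc where $\gamma'\ne0$, hence
\begin{equation}\label{curves}
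\nu(\gamma(t))\cdot\gamma'(t)=0\qquad\text{for a.e. }t\in\gamma^{-1}(E).
\end{equation}

{\em Step 2: the higher derivatives.} We claim that for every null Borel set $F\subset\R^d\times\R$ there are Borel functions $a_\alpha:F\to\R$ such that, whenever $f$ is of class $C^{|\alpha|}$ on an open subset of $\R^d$,
\begin{equation}\label{jets}
\partial^\alpha f(w)=a_\alpha(w,f(w))\qquad\text{for a.e. $w$ with }(w,f(w))\in F.
\end{equation}
By polarization, $\partial^\alpha$ is a linear combination of pure directional derivatives of order $|\alpha|$. After a rotation it is thus enough to write $w=(s,t)\in\R^{d-1}\times\R$ and to find, for each $k$, a function $b_k$ which satisfies \eqref{jets} for the derivative $\partial_t^k$.

We take $b_0(s,t,y):=y$. Suppose that $b_0,\dots,b_k$ have been found, and define
\[
\Lambda:F\to\R^{d-1}\times J^k,\qquad\Lambda(s,t,y):=\big(s,t,b_0(s,t,y),\dots,b_k(s,t,y)\big).
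\]
The set $\Lambda(F)$ is Borel, being the graph of a Borel map, and it is null because it lies in $F\times\R^k$. Case (B) of the Lemma gives a field of $2\times2$ matrices $(M_{ij})$ on $\Lambda(F)$, with trace at least $1$. We set
\[
b_{k+1}:=-\frac{M_{11}M_{21}+M_{12}M_{22}}{M_{21}^2+M_{22}^2}\circ\Lambda ,
\]
with value $0$ where the denominator vanishes.

Let $f$ be of class $C^{k+1}$, let $s$ be outside the exceptional set of the Lemma and let $I$ be a compact interval such that $\{s\}\times I$ lies in the domain of $f$. The injective $C^1$ curve $\gamma(t):=(t,f(s,t),\dots,\partial_t^kf(s,t))$ satisfies $\gamma'=X_1+gX_2$, where $g:=\partial_t^{k+1}f(s,\cdot)$. For $j=1,2$ we have therefore
\[
\Big|\int_I\big(X_1X_j\varphi(\gamma)+g\,X_2X_j\varphi(\gamma)\big)\,dt\Big|=\Big|\int_I\frac{d}{dt}X_j\varphi(\gamma)\,dt\Big|\le2\|\nabla\varphi\|_\infty ,
\]
that is, the measures $\gamma_\#\big((\mathbf e_1+g\,\mathbf e_2)\otimes\mathbf e_j\,\Leb^1\res I\big)$ are admissible. It follows that
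\[
M_{11}+gM_{21}=M_{12}+gM_{22}=0\quad\text{at }(s,\gamma(t))
\]
for a.e. $t\in I$ with $(s,\gamma(t))\in\Lambda(F)$. At such a point $(M_{21},M_{22})\ne0$, since $M\ne0$, and so $g$ equals the quotient that defines $b_{k+1}$. By the inductive assumption, $(s,\gamma(t))=\Lambda(s,t,f(s,t))$ for a.e. $(s,t)$ with $(s,t,f(s,t))\in F$. The set of $(s,t)$ where \eqref{jets} fails for $b_{k+1}$ is Borel, so Fubini's theorem shows that it is null. This proves the claim.

{\em Step 3: conclusion.} For $i=1,\dots,n$, let $a^i_\alpha$ be the functions given by Step 2 for the set $E$ when $x_i$ is the dependent variable. Given $x\in E$, let $i$ be the first index with $\nu_i(x)\neq0$. We define $\mathcal S_x$ as the formal graph over $\{x_i=0\}$ which passes through $x$, has normal $\nu(x)$, and has derivatives $a^i_\alpha(x)$ for $|\alpha|\ge2$.

Let $\Sigma$ be a $C^k$ hypersurface. Applying \eqref{curves} to the coordinate lines of its charts, we see that $T_x\Sigma=\nu(x)^\perp$ for $\Hau^{n-1}$-a.e. $x\in\Sigma\cap E$. For each $i$, the part of $\Sigma$ where the $i$-th component of the normal is not zero is a countable union of $C^k$ graphs over $\{x_i=0\}$. Property (i) follows from \eqref{jets} applied to these graphs.
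\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
For $J\subset\{1,\dots,n\}$ let $\pi_J:\R^n\to\R^J$ be the coordinate projection. If $\#J=d+1$, then $\pi_J(E)$ lies in a null Borel set $E_J\subset\R^J$; let $\nu_J$ be its normal field. For $x\in E$ consider
\[
W(x):=\{v\in\R^n:\ \nu_J(\pi_Jx)\cdot\pi_Jv=0\text{ whenever }\#J=d+1\}.
\]
No such $\pi_J$ maps $W(x)$ onto $\R^J$, hence $\dim W(x)\le d$. By \eqref{curves}, applied to the projections of the coordinate lines of $\Sigma$, we have $T_x\Sigma=W(x)$ for $\Hau^d$-a.e. $x\in\Sigma\cap E$. Let $I$ be the first set of $d$ indices such that $\pi_I$ is injective on $W(x)$. We let $\mathcal S_x$ be the formal graph over $\R^I$ whose component of index $i\notin I$ has the derivatives assigned by \eqref{jets}, for the set $E_{I\cup\{i\}}$, at the point $\pi_{I\cup\{i\}}x$. One concludes as in Step 3 above, component by component.
\end{proof}

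\begin{proof}[Proof of Corollary \ref{c2}]
Let $\mu_t:=(\mathrm{ev}_t)_\#\mathbb P$ and let $F\subset T\times\R$ be a null Borel set carrying the singular part of $\int_T\delta_t\otimes\mu_t\,dt$. For a.e. $t$, the restriction of $\mu_t$ to $\{y:(t,y)\notin F\}$ is absolutely continuous. With $a_\alpha$ as in \eqref{jets}, set
\[
G_t:=\{f\in\mathcal O:\ (t,f(t))\in F\text{ and }\partial^\alpha f(t)=a_\alpha(t,f(t))\text{ for all }\alpha\}.
\]
Two functions in $G_t$ with the same value at $t$ have the same Taylor series there, so they coincide. By \eqref{jets} and Fubini's theorem, for a.e. $t$ the set $G_t$ contains $\mathbb P$-almost every $f$ with $(t,f(t))\in F$. This proves the first assertion.

For the second one, apply the first to the average of the two measures. For a suitable $t$ they are both concentrated on $G_t$ and have the same image under $\mathrm{ev}_t$. They are then equal, since an injective Borel map between standard Borel spaces has a Borel inverse on its image.
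\end{proof}

Here is the promised derivation of Solomyak's theorem. Let $T=(\frac12,1)$ and $f(t)=\sum_{j\ge0}\omega_jt^j$, with independent fair signs $\omega_j$. Suppose that the conclusion of Corollary \ref{c2} holds at $t$ and that the law of $f(t)$ is singular. Then $f(t)$ determines $\omega_0$ almost surely. If $\xi$ is independent and uniform in $[0,1]$, the conditional entropy $h(\eps):=H(\omega_0\,|\,f(t)+\eps\xi)$ thus tends to $0$ with $\eps$. By the chain rule and self-similarity,
\[
H\big(\omega_0,\dots,\omega_{N-1}\,\big|\,f(t)+t^N\xi\big)=\sum_{j=1}^Nh(t^j)=o(N).
\]
But $f(t)$ is bounded, so the mutual information between the signs and $f(t)+t^N\xi$ is at most $N\log\frac1t+O(1)$. This gives $\log2\le\log\frac1t$, which is false. By the Jessen--Wintner law of pure types, the law of $f(t)$ is absolutely continuous for a.e. $t\in(\frac12,1)$.

It remains to prove the Lemma. Its first step is a quantitative form of the weak-type argument of \cite{DR}; compare \cite{BW,DGMV}. By duality we obtain small functions $\varphi$ with $\nabla^r\varphi$ bounded and $L\varphi\ge1$ on a prescribed small set. Related constructions for the divergence appear in \cite{DM} and \cite[Section 4]{Q}. The field $M$ is then extracted from the derivatives $\nabla^r\varphi$ by a law of large numbers. We use averages because they converge almost everywhere without passing to a subsequence, which would depend on $\mu$.

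\begin{proof}[Proof of the Lemma]
Let $\delta_\eta$ be the dilations of $\G$ and $Q$ its homogeneous dimension. We shall use the following classical facts. The operator $L$ is formally self-adjoint and has a fundamental solution $\Gamma$, smooth outside the origin, with $g=(Lg)*\Gamma$ for $g\in C_c^\infty(\G)$. It is homogeneous of degree $r-Q$, up to the addition in case (A), when $r\geq Q$, of a homogeneous polynomial of degree $r-Q$ times $\log|z|$; see \cite[Theorem 7.1.20]{H} and \cite[Section 2]{F}. One has $(X_ig)*\Gamma=g*X_i^R\Gamma$, where the $X_i^R$ are the corresponding right-invariant fields. The right-invariant horizontal derivatives of $\Gamma$ of order less than $r$ belong to $L^p_{\rm loc}$ for some $p>1$. Those of order $r$ are distributions homogeneous of degree $-Q$ and smooth outside the origin, and convolution with such a distribution is of weak type $(1,1)$ \cite[Chapter 6]{FS}.

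{\em Step 1: an estimate for functions with small support.} There are $C_0\geq 1/|\lambda|$ and $\beta>0$ with the following property. Let $0<\eta\le1$ and let $g\ge0$, $e_0,\dots,e_r$ be smooth integrable functions on $\G$ such that
\begin{equation}\label{eq}
\int g\,L\varphi=\sum_{j=0}^r\int\langle e_j,\nabla^j\varphi\rangle\qquad\text{for all }\varphi\in C_c^\infty .
\end{equation}
If $|\{g\ne0\}|\le\beta\eta^Q$, then
\begin{equation}\label{est}
\int g\le C_0\|e_r\|_1+\eta\sum_{j<r}\|e_j\|_1 .
\end{equation}

Replacing $g,e_j$ by $g\circ\delta_\eta$, $\eta^{r-j}e_j\circ\delta_\eta$, we may take $\eta=1$. Below, $\beta\in(0,1)$ is to be chosen and $C$ does not depend on it.

Assume first that all the functions are supported in a fixed ball $B$, and put $a:=\|e_r\|_1$, $b:=\sum_{j<r}\|e_j\|_1$. Fix $\psi\in C_c^\infty(\G)$ with $0\le\psi\le1$ and $\psi=1$ on $B$. Equation \eqref{eq} reads $Lg=\sum_j(\nabla^j)^*e_j$, so that $g=v+w$ with
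\[
v:=\big((\nabla^r)^*e_r\big)*\Gamma,\qquad w:=\sum_{j<r}\big((\nabla^j)^*e_j\big)*\Gamma .
\]
For all $\tau>0$ we have
\[
|\{|v|>\tau\}|\le\frac{Ca}\tau,\qquad\|w\|_{L^p(\spt\psi)}\le Cb,\qquad\Big|\int\psi v\Big|\le Ca .
\]
The last bound holds because $\int\psi v=\int_B\langle e_r,\nabla^r(\psi*\check\Gamma)\rangle$, where $\check\Gamma(z):=\Gamma(z^{-1})$, and $\psi*\check\Gamma$ is smooth. The set $\{g\ne0\}\cup\{|v|>a/\beta\}$ has measure at most $C\beta$, and outside it $|w|=|v|\le a/\beta$. By H\"older's inequality, with $\theta:=1-1/p$,
\begin{equation}\label{loc}
\int g=\int\psi v+\int\psi w\le C\beta^{-1}a+C\beta^\theta b .
\end{equation}
By left invariance the same estimate holds on every translate $zB$.

In the general case fix $\chi\in C_c^\infty(B)$ with $\chi\ge0$ and $\int\chi=1$, and let $\chi_z:=\chi(z^{-1}\cdot)$. Testing \eqref{eq} with $\chi_z\varphi$, we see that $\chi_zg$ solves an equation of the same form with smooth data supported in $zB$. The datum of order $r$ is $\chi_ze_r$, and the others are pointwise bounded by $C(g+\sum_{j\le r}|e_j|)$. We apply \eqref{loc} to $\chi_zg$ and integrate in $z\in\G$ to get
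\[
\int g\le C\beta^{-1}\|e_r\|_1+C\beta^\theta\Big(\int g+\sum_{j<r}\|e_j\|_1\Big).
\]
Choosing $\beta$ with $C\beta^\theta\le\frac12$ gives \eqref{est}.

{\em Step 2: duality.} Let $0<\eta\leq1$ and let $U\subset\R^\ell\times\G$ be an open set all of whose sections $U_s\subset\G$ have measure at most $\beta\eta^Q$. We claim that there is a Borel function $\varphi$ on $\R^\ell\times\G$ whose distributional derivatives satisfy, almost everywhere,
\begin{equation}\label{phi}
|\nabla^j\varphi|\le2\eta\quad(0\le j<r),\qquad|\nabla^r\varphi|\le2C_0,\qquad L\varphi\ge1\ \text{ in }U .
\end{equation}
Let $\mathcal F$ be the symmetric convex set of all $\varphi\in C_c^\infty(\R^\ell\times\G)$ satisfying the first two conditions. By weak$^*$ compactness in $L^\infty$, it suffices to find for each compact $K\subset U$ some $\varphi\in\mathcal F$ with $L\varphi>1$ on $K$.

Suppose that there is none. Separating $\{L\varphi|_K:\varphi\in\mathcal F\}$ from the open convex set $\{f\in C(K):\min f>1\}$, we find a probability measure $\sigma$ on $K$ with $\int L\varphi\,d\sigma\le1$ for all $\varphi\in\mathcal F$. The Hahn--Banach and Riesz theorems then give finite vector measures $\sigma_0,\dots,\sigma_r$ such that, for all $\varphi\in C_c^\infty$,
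\[
\int L\varphi\,d\sigma=\sum_{j=0}^r\int\langle\nabla^j\varphi,d\sigma_j\rangle,\qquad2C_0\|\sigma_r\|+2\eta\sum_{j<r}\|\sigma_j\|\le1 .
\]
We mollify $\sigma,\sigma_j$ by convolution on the left in the group $\R^\ell\times\G$, which commutes with the $X_i$. This produces smooth functions $g\geq 0$ and $e_j$, with $\spt g\subset U$, $\int g=1$ and $\|e_j\|_1\le\|\sigma_j\|$, which satisfy \eqref{eq} on every slice $\{s\}\times\G$. Integrating \eqref{est} in $s$ we obtain $1\le\frac12$, and the claim is proved.

{\em Step 3: neighbourhoods with small sections.} For each $h\ge1$, cover $E$ by open boxes $A_i\times B_i\subset\R^\ell\times\G$ with $\sum_i|A_i||B_i|\le4^{-h}$, and set
\[
O_h:=\bigcup_i\Big\{s\in A_i:\ \sum_{j\le i}|B_j|\mathbf 1_{\overline{A_j}}(s)<2^{-h}\Big\}\times B_i .
\]
This set is open and all its sections have measure at most $2^{-h}$. By Markov's inequality, $E_s\subset(O_h)_s$ for all $s$ outside a set of measure at most $2^{-h}$. Hence, after removing from $E$ the slices over a null Borel set of parameters, we have $E\subset\bigcup_{h\ge H}O_h$ for every $H$. On the removed slices $M$ can be taken constant. We may thus assume that $E$ has open neighbourhoods whose sections are uniformly as small as we please. We may also assume that $E$ is bounded, since $M$ will take values in the fixed nonempty compact convex set
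\[
\mathcal K:=\{M\in V:\ |M|\le2C_0,\ \langle\lambda,M\rangle\ge1\}.
\]

From now on admissible measures are normalized so that $\|\mu\|\le1$ and $C_\mu\le1$. When $s$ is given, we regard them as measures on $\{s\}\times\G$.

{\em Step 4: the splitting procedure.} Let $\zeta\in C_c^\infty(\R^\ell\times\G)$, $0\le\zeta\le1$, and let $\eps>0$. We construct nonnegative functions $\zeta_i\in C_c^\infty$ and Borel maps $M_i:\R^\ell\to\mathcal K$, $i\ge1$, such that
\begin{equation}\label{split}
\sum_i\zeta_i\le\zeta,\qquad\sum_i\zeta_i=\zeta\ \text{ on }E,\qquad\operatorname{diam}\spt\zeta_i\le\eps,
\end{equation}
and such that, for all $s$ outside a null set and all admissible $\mu$,
\begin{equation}\label{drift}
\Big|\sum_i\Big\langle M_i(s),\int\zeta_i\,d\mu\Big\rangle\Big|\le2C_0\int\Big(\zeta-\sum_i\zeta_i\Big)d|\mu|+\eps .
\end{equation}

By \eqref{adm} and the Leibniz rule, for every $\chi\in C_c^\infty(\R^\ell\times\G)$ there is $c(\chi)$, independent of $s$ and $\mu$, with
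\begin{equation}\label{leib}
\Big|\int\chi\langle\nabla^r\psi,d\mu\rangle\Big|\le c(\chi)\max_{j<r}\sup_{\spt\chi(s,\cdot)}|\nabla^j\psi|\qquad\text{for all }\psi\in C^\infty(\G).
\end{equation}
Fix $\eta\le1$ with $2\eta\,c(\zeta)\le\eps/3$. Steps 3 and 2 provide an open set $U\supset E$ and a function $\varphi$ as in \eqref{phi}. For a.e. $s$ the function $\varphi(s,\cdot)$ satisfies \eqref{phi} on the slice, and we consider only these $s$.

Let $\varphi^\tau$ be the left mollification of $\varphi$ at scale $\tau$ in the variable $z\in\G$ alone; it satisfies the first two bounds in \eqref{phi} everywhere on the slice. Let $(\chi_i)_{i\ge1}\subset C_c^\infty(U)$ be a partition of unity of $U$. For $j<r$ the functions $\nabla^j\varphi(s,\cdot)$ have bounded horizontal gradient, so they are Lipschitz for the Carnot--Carath\'eodory distance, uniformly in $s$. We can therefore choose $\tau_i>0$, independent of $s$, so that on $\spt\chi_i$
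\[
\nabla^r\varphi^{\tau_i}\in\mathcal K\qquad\text{and}\qquad c(\zeta\chi_i)\,|\nabla^j(\varphi^{\tau_i}-\varphi^\tau)|\le2^{-i}\eps/3\quad\text{for }j<r,\ \tau\le\tau_i .
\]
Given $N$, take $\tau:=\min_{i\le N}\tau_i$ and write
\[
\sum_{i\le N}\zeta\chi_i\nabla^r\varphi^{\tau_i}=\zeta\nabla^r\varphi^\tau+\sum_{i\le N}\zeta\chi_i\nabla^r(\varphi^{\tau_i}-\varphi^\tau)-\zeta\Big(1-\sum_{i\le N}\chi_i\Big)\nabla^r\varphi^\tau .
\]
We integrate against $\mu$, use \eqref{leib} for the first two terms on the right and let $N\to\infty$. This gives
\[
\Big|\sum_i\int\zeta\chi_i\langle\nabla^r\varphi^{\tau_i},d\mu\rangle\Big|\le\frac{2\eps}3+2C_0\int\zeta(1-\mathbf 1_U)\,d|\mu| .
\]
For fixed $i$, the functions $\nabla^r\varphi^{\tau_i}(s,\cdot)$ are locally equicontinuous. So we can split $\zeta\chi_i$ into finitely many smooth nonnegative pieces, with supports of diameter at most $\eps$, such that $\nabla^r\varphi^{\tau_i}$ oscillates by at most $\eps/3$ on each slice of each support. To a piece and a parameter $s$ we attach the mean of $\nabla^r\varphi^{\tau_i}(s,\cdot)$ weighted by that piece, or a fixed element of $\mathcal K$ if the mean is not defined. These vectors lie in $\mathcal K$ and are Borel in $s$. Substituting them for $\nabla^r\varphi^{\tau_i}$ changes the last sum by at most $\eps/3$. Relabelling the pieces as $\zeta_i$ and the vectors as $M_i(s)$, we obtain \eqref{split} and \eqref{drift}.

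{\em Step 5: definition of $M$.} Choose $\zeta_\emptyset\in C_c^\infty$ with $0\le\zeta_\emptyset\le1$ and $\zeta_\emptyset=1$ on $E$. Choose also numbers $\eps_w>0$, indexed by the finite words $w$ of positive integers, with $\sum_w\eps_w\le1$. Applying Step 4 recursively to $(\zeta_w,\eps_w)$ we obtain $\zeta_{wi}$ and $M_{wi}$ for $i\ge1$. The remainder is recorded by an additional letter $0$: we put
\[
\zeta_{w0}=\zeta_{w00}=\dots:=\zeta_w-\sum_{i\ge1}\zeta_{wi}.
\]
We set $\zeta_v:=0$ for all other words $v$ containing a zero, and $M_v:=0$ for every word containing a zero. Now $\zeta_v=\sum_{i\ge0}\zeta_{vi}$ for all words $v$. Hence, for every $x\in\R^\ell\times\G$, there is a measure $\pi_x$ on the space of sequences $\omega=(\omega_1,\omega_2,\dots)$ of nonnegative integers which gives mass $\zeta_v(x)$ to the sequences beginning with $v$. It is Borel in $x$. Let $S$ be the set of sequences without zeros. By \eqref{split}, for $x\in E$ the measure $\pi_x$ is a probability concentrated on $S$.

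Write $\omega|j:=(\omega_1,\dots,\omega_j)$. For $\omega\in S$ let $\overline M(s,\omega)\in\mathcal K$ be a limit point, as $N\to\infty$, of
\[
\frac1N\sum_{j=1}^NM_{\omega|j}(s).
\]
By the selection theorem already used, $\overline M$ can be taken Borel. We define
\[
M(x):=\int_S\overline M(s,\omega)\,d\pi_x(\omega)\in\mathcal K\qquad\text{for }x=(s,z)\in E .
\]

{\em Step 6: the law of large numbers.} Let $s$ be outside the countably many null sets coming from Step 4, and let $\mu=\vec\mu\,|\mu|$ be admissible. Consider the finite measure $\Pi:=\int\delta_x\otimes\pi_x\,d|\mu|(x)$ on the pairs $(x,\omega)$; we may assume that $\Pi\ne0$. Let $\mathbb E_j$ be the conditional expectation given $\omega|j$, and put
\[
p_j:=\mathbb E_j[\vec\mu(x)],\qquad Y_j:=\langle M_{\omega|j}(s),p_j\rangle .
\]
Then $Y_j$ is a function of $\omega|j$ and $|Y_j|\le2C_0$. For a word $w$ of length $j$,
\[
\int_{\{\omega|j=w\}}Y_{j+1}\,d\Pi=\sum_{i\ge1}\Big\langle M_{wi}(s),\int\zeta_{wi}\,d\mu\Big\rangle ,
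\]
and this vanishes if $w$ contains a zero. For distinct words $w$ without zeros, the events ``$\omega$ begins with $w0$'' are disjoint. Summing \eqref{drift} over these words we thus get
\[
\sum_{j\ge0}\int|\mathbb E_jY_{j+1}|\,d\Pi\le2C_0\sum_w\int\zeta_{w0}\,d|\mu|+\sum_w\eps_w\le2C_0+1 .
\]
In particular $\mathbb E_jY_{j+1}\to0$ $\Pi$-a.e. The martingale $\sum_j(Y_j-\mathbb E_{j-1}Y_j)/j$ is bounded in $L^2(\Pi)$, so it converges a.e., and Kronecker's lemma yields
\begin{equation}\label{lln}
\frac1N\sum_{j=1}^NY_j\to0\qquad\Pi\text{-a.e.}
\end{equation}
For $\Pi$-a.e. $(x,\omega)$ with $\omega\in S$, the point $x$ lies in all the sets $\spt\zeta_{\omega|j}$, whose diameters tend to $0$. On the event $\{\omega\in S\}$, therefore, $x$ agrees a.e. with a Borel function of $\omega$, and the martingale convergence theorem gives $p_j\to\vec\mu(x)$ a.e. on this event. Together with \eqref{lln}, this implies that
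\[
\langle\overline M(s,\omega),\vec\mu(x)\rangle=0\qquad\text{for $\Pi$-a.e. $(x,\omega)$ with }\omega\in S .
\]
Integrating with respect to $\pi_x$, we conclude that $\langle M(x),\vec\mu(x)\rangle=0$ for $|\mu|$-a.e. $x\in E$.
\end{proof}

\end{document}
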